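\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mainthm}{Theorem \ref{main}}
\newtheorem*{twicethm}{Theorem \ref{twice}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{A universal bound for cosmetic twisting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Twisting $q$ times along a framed link with $k$ components produces a family of 3-manifolds $M_q$. We show that either the $M_q$ are all homeomorphic or no manifold appears among them more than $N(k)$ times, where $N(k)$ depends only on $k$. In particular, when any knot is twisted along any annulus, either the knot never changes or each knot type appears a universally bounded number of times. The same holds for twisted closures of a tangle of any genus and any number of strands. When the knot and the boundary of the annulus form a hyperbolic link, we also show that, apart from a universally bounded number of twists, no knot appears more than twice. The main tools are a holomorphic chart of universal radius on hyperbolic Dehn surgery space and a bound on how often volume can repeat along a polynomial curve in that space.
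\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact, connected, oriented 3-manifold whose boundary is a (possibly empty) union of tori, and let $c_1\cup\dots\cup c_k$ be a link in its interior. Let $\mu_j$ be the meridian of $c_j$, and choose a longitude $\lambda_j$ and a nonzero integer $n_j$. For $q\in\Z$, let $M_q$ be the result of Dehn surgery along the slopes $\mu_j+qn_j\lambda_j$. We call $(M_q)$ a \emph{twist family of rank $k$}. Such families arise whenever a knot is twisted along a disc or an annulus, or a gluing map is changed by powers of a multitwist. We ask how often the same manifold can recur, and prove:

\begin{theorem}\label{main}
For each $k$ there is a constant $N(k)$ such that every twist family of rank $k$ satisfies one of the following:
\begin{enumerate}
\item every $M_q$ is orientation-preservingly homeomorphic to $M_0$;
\item no manifold is homeomorphic to $M_q$ for more than $N(k)$ values of $q$.
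\end{enumerate}
\end{theorem}

The point is that $N(k)$ does not depend on $M$, the link, the longitudes or the integers $n_j$. For a single hyperbolic link, finiteness follows from Thurston's Dehn surgery theorem \cite{Th}. Futer, Purcell and Schleimer \cite{FPS} gave effective bounds for cosmetic fillings, but these depend on the length of the shortest geodesic. For $k\geq2$ one cannot hope to argue by bounding the distance between slopes that give the same manifold: in Section \ref{examples} we exhibit families in which $M_q\cong M_{q'}$ with $|q-q'|$ arbitrarily large.

Our motivation comes from annulus twists. Let $K\subset S^3$ be a knot, let $A$ be an embedded annulus with $\partial A\cap K=\varnothing$, and let $K_q$ be the result of twisting $K$ around $A$ a total of $q$ times (Definition \ref{annulusdef}). Taylor \cite{Ta} proved that at most two of the $K_q$ are unknots, provided that $K$ is an unknot and that $A$ lies in a sphere, meets $K$ once and is sufficiently incompressible. We drop all of these hypotheses and replace the unknot by an arbitrary knot, at the cost of a larger constant.

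\begin{theorem}\label{annulus}
There is a universal constant $N$ such that, for every knot $K\subset S^3$ and every annulus $A$, either all the knots $K_q$ are isotopic or no knot type occurs among them more than $N$ times.
\end{theorem}

For twisting along a disc, Kouno, Motegi and Shibuya \cite{KMS} showed that, outside the trivial cases, each knot type occurs finitely often. They and Mathieu \cite{Ma} also determined when the unknot recurs. Osoinach \cite{Os} used annulus twists to construct infinitely many knots with a common surgery, and told the knots apart by hyperbolic volume. Later work \cites{AJLO,BGL} distinguishes the knots under various hypotheses on $A$, and Abe and Tagami \cite{AT} ask when such a twist can return the original knot. By Theorem \ref{annulus}, if just one twist changes the knot, then any $m$ distinct twists give at least $m/N$ different knots.

In the hyperbolic case we can say precisely what happens away from a bounded set of exceptions.

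\begin{theorem}\label{twice}
There is a universal constant $N'$ such that, whenever the link $K\cup\partial A$ is hyperbolic, one can discard at most $N'$ values of $q$ so that no three of the remaining knots $K_q$ are isotopic.
\end{theorem}

The word ``three'' cannot be replaced by ``two'' (Example \ref{borromean}).

Taylor deduced his result from the fact that a nontrivial arc in an unknotted solid torus has at most two unknot closures. Theorem \ref{main} also applies to closures, with no restriction on the genus, the number of strands or the knot type.

\begin{corollary}\label{closures}
Suppose that a closed surface $S$ divides $S^3$ into $V$ and $W$, and divides a knot into tangles $\psi\subset V$ and $\phi\subset W$. Let $g$ be a homeomorphism of $W$ that restricts on $S$ to a product of powers of Dehn twists about $k$ disjoint curves missing $\partial\psi$. Then either the closures $\psi\cup g^q(\phi)$ are all isotopic, or no knot type occurs among them more than $N(k)$ times.
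\end{corollary}

The hyperbolic part of Theorem \ref{main} is the following statement. Polynomials of degree greater than one are needed even for annulus twists.

\begin{theorem}\label{volume}
For all $k$ and $D$ there is a constant $N(k,D)$ with the following property. Let $H$ be an orientable, possibly disconnected, hyperbolic 3-manifold of finite volume, and choose cusps $T_1,\dots,T_r$ with $1\le r\le k$. For each $j$, let $s_j(q)$ be a nonconstant polynomial of degree at most $D$, with coefficients in $H_1(T_j;\R)$, whose value at every integer is a primitive integral class. Then the Dehn filling $H(s(q))$ is hyperbolic for all but at most $N(k,D)$ integers $q$, and no number is the volume of $H(s(q))$ for more than $N(k,D)$ integers $q$.
\end{theorem}

We do not compute any of these constants, so we do not recover the sharp bounds of \cite{Ta}. We also leave open whether one bound governs all closures of a tangle at once, rather than one twist family at a time.

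\subsection{Notation}
A \emph{slope} on a torus $T$ is a primitive class in $H_1(T;\Z)$, up to sign. We write $\Delta$ for the algebraic intersection pairing on $H_1(T;\R)$, and $\tau_\lambda(x)=x+\Delta(\lambda,x)\lambda$ for the Dehn twist about a slope $\lambda$. For a holomorphic function $F$, put $F^*(q)=\overline{F(\bar q)}$. A quantity is \emph{bounded} if it has a bound depending only on $k$ and $D$. A statement holds for \emph{almost all} $q$ if it fails for a bounded number of integers.

We use the prime and JSJ decompositions, geometrization, and the classification of Seifert fibrations; see \cites{AFW,Sc}. A \emph{Klein piece} is an orientable twisted $I$-bundle over the Klein bottle. It has two Seifert fibrations, whose fibers form a basis for the first homology of its boundary.

\subsection{Outline}
Section \ref{background} recalls what we need about hyperbolic Dehn filling, and Section \ref{families} sets up presentations of twist families. Section \ref{examples} gives examples. In Section \ref{applications} we deduce Theorem \ref{annulus} and Corollary \ref{closures} from Theorem \ref{main}. Section \ref{chart} shows that Thurston's holomorphic coordinates extend to a ball of radius $\pi/8$, whatever the manifold. In Section \ref{counting} we use this to estimate the higher derivatives of volume, and obtain Theorem \ref{volume} from Rolle's theorem. Section \ref{mainproof} proves Theorem \ref{main}, and Section \ref{hypannulus} proves Theorem \ref{twice}.

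\section{Background on hyperbolic Dehn filling}\label{background}

Let $H$ be a connected, oriented hyperbolic 3-manifold of finite volume. Choose cusps $T_1,\dots,T_r$; all other cusps will remain complete throughout. Rescaling a horospherical cross-section to have area one gives an $\R$-linear isomorphism $z_j\colon H_1(T_j;\R)\to\C$. The \emph{normalized length} of $x$ is $L(x)=|z_j(x)|$. Note that $|\Delta(x,y)|\le L(x)L(y)$.

In a deformation of the hyperbolic structure, the logarithm of the holonomy along $T_j$ extends to an $\R$-linear map $h_j\colon H_1(T_j;\R)\to\C$. If $T_j$ is still a cusp, then $h_j=0$ and its \emph{Dehn surgery coefficient} is $\gamma_j=\infty$. Otherwise $h_j$ is an isomorphism, and $\gamma_j$ is defined by $h_j(\gamma_j)=2\pi i$. If each $\gamma_j$ is a primitive integral class or $\infty$, the completion is a hyperbolic structure on the filled manifold $H(\gamma)$.

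Let $U$ be the open ball $\{\gamma:\sum_jL(\gamma_j)^{-2}<1/64\}$, centered at $(\infty,\dots,\infty)$. The following combines the local rigidity theorem of Hodgson and Kerckhoff with their Theorem 5.11, in which the constant is $7.5832$ rather than $8$.

\begin{theorem}[Hodgson--Kerckhoff \cite{HK}]\label{HK}
Every $\gamma\in\overline U$ is the Dehn surgery coefficient of a hyperbolic structure, obtained from the complete structure by deforming along the ray from the center to $\gamma$. Near each of these structures, hyperbolic structures are parameterized by their Dehn surgery coefficients.
\end{theorem}

Since $\overline U$ is star-shaped, these structures depend continuously on $\gamma$ and identify $U$ with an open subset of the deformation space. Thus $U$ is a complex manifold of dimension $r$ on which each function $h_j(x)$ is holomorphic.

We use two more standard facts. First, if $x_j,y_j$ is a basis of $H_1(T_j;\Z)$, then the functions $h_j(x_j)$ are holomorphic coordinates near the complete structure. There, $h_j(y_j)/h_j(x_j)$ is holomorphic and tends to $z_j(y_j)/z_j(x_j)$ \cites{Th,NZ}. Second, let
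\[
A_j=\big|\im\big(\overline{h_j(x_j)}\,h_j(y_j)\big)\big|
\]
be the \emph{visual area}. Volume is continuous on $U$. If $\gamma_j=x/t$ varies with $t>0$ and the other coefficients are fixed, then the Schl\"afli formula \cites{Ho,HK} reads
\begin{equation}\label{schlafli}
\frac{d}{dt}\vol=-\frac{A_j}{2t}.
\end{equation}

\begin{lemma}\label{short}
Let $s_j(q)$ be as in Theorem \ref{volume}. The number of integers $q$ with $L(s_j(q))\le L_0$ is bounded in terms of $L_0$ and $D$.
\end{lemma}
\begin{proof}
We count slopes as in \cite{Ag}. Choose a prime $p>L_0^2$. Distinct slopes of normalized length at most $L_0$ have $0<|\Delta|<p$, so they have distinct images in the projective line over $\Z/p$. Hence there are at most $p+1$ of them. Each equals $\pm s_j(q)$ for at most $2D$ values of $q$.
\end{proof}

\section{Twist families}\label{families}

\subsection{Terminology and preliminary results}

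\begin{definition}
Let $X$ be a compact, connected, oriented 3-manifold with toral boundary. A \emph{site} is a boundary torus together with distinct slopes $\alpha,\lambda$ and a nonzero integer $n$. We call $\lambda$ its \emph{direction} and put $s(q)=\tau_\lambda^{nq}(\alpha)$. A boundary torus that is not a site is \emph{free}. Given a collection of sites, let $X(q)$ be the result of filling each along its slope $s(q)$. We call $X$ a \emph{presentation} of $(M_q)$ if $X(q)$ is orientation-preservingly homeomorphic to $M_q$ for every $q$.
\end{definition}

The exterior of $c_1\cup\dots\cup c_k$ is a presentation with $k$ sites. The slope $s(q)$ is a linear polynomial whose leading coefficient is a multiple of $\lambda$. The next lemma describes what happens when twists are composed.

\begin{lemma}\label{pingpong}
Let $G(q)=\tau_{\lambda_m}^{n_mq}\cdots\tau_{\lambda_1}^{n_1q}$, where $m\ge1$, each $n_i\neq0$, and consecutive slopes $\lambda_i$ are distinct. Let $v(q)$ be a nonzero polynomial with coefficients in $H_1(T;\R)$ whose leading coefficient is not a multiple of $\lambda_1$. Then $G(q)v(q)$ has degree $\deg v+m$, and its leading coefficient is a multiple of $\lambda_m$.
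\end{lemma}
\begin{proof}
Use the formula $\tau_\lambda^{nq}v=v+nq\,\Delta(\lambda,v)\lambda$ and induct on $m$.
\end{proof}

\subsection{Minimal presentations}
The \emph{pieces} of $X$ are the JSJ pieces of those prime summands of $X$ that are not solid tori or $T^2\times I$. Each piece is hyperbolic or Seifert fibered. We fiber Klein pieces over the disc with two cone points. A site is \emph{passive} if it lies on a Seifert piece and its direction is the fiber; otherwise it is \emph{active}.

A presentation is \emph{minimal} if it has as few sites as possible and, subject to that, as few pieces as possible.

\begin{lemma}\label{minimal}
In a minimal presentation $X$, the following hold.
\begin{enumerate}
\item The direction of a site does not bound a disc in $X$. Nor does it cobound an annulus with a curve on a free torus or with the direction of another site.
\item If a piece $P$ carries a passive site $(\alpha,\lambda,n)$, then $P$ carries no other passive site and has no free torus. Moreover, the filling $P(\alpha)$ is not a solid torus.
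\end{enumerate}
\end{lemma}
\begin{proof}
Suppose there is a disc or annulus as in (1). Twisting along it $\pm nq$ times gives a homeomorphism of $X$ taking $s(q)$ to $\alpha$. If the annulus ends on another site, this changes the integer $n'$ of that site to $n'\pm n$. So we may fill the first site along $\alpha$ once and for all, and likewise the second if $n'\pm n=0$. This gives a presentation with fewer sites, proving (1).

The first two assertions of (2) follow from (1), using vertical annuli. Suppose $P(\alpha)$ is a solid torus, with boundary $J$ and meridian $\alpha'$. Then $\alpha'$ is not the fiber $\lambda$. Twisting along a vertical annulus shows that $P(s(q))$ is a solid torus with meridian $\tau_\lambda^{\pm nq}(\alpha')$. If $J$ is a JSJ torus, delete $P$ and make $J$ a site. Otherwise $J$ is already a site, and we replace the summand $P$ by a copy of $T^2\times I$ with two sites. Either way the number of sites is unchanged and the number of pieces drops, a contradiction.
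\end{proof}

\section{Examples}\label{examples}

\begin{definition}\label{annulusdef}
Let $K\subset S^3$ be a knot and let $A$ be an annulus whose boundary $c_1\cup c_2$ is disjoint from $K$. Let $\lambda_j$ be the longitude of $c_j$ determined by $A$. Surgery along $\mu_1+q\lambda_1$ and $\mu_2-q\lambda_2$ returns $S^3$, and $K_q$ is the image of $K$.
\end{definition}

The first example shows that the number two in Taylor's theorem does not survive in general.

\begin{example}
Let $K$ be the $(1,0)$-curve on a Heegaard torus, and let $A$ be a thin annulus crossing the torus along a $(1,1)$-curve. Twisting around $A$ acts on the torus as a Dehn twist. With a suitable sign convention, $K_q$ is the $(q+1,q)$ torus knot. It is trivial exactly when $q\in\{-2,-1,0,1\}$. Thus $N\ge4$ in Theorem \ref{annulus}.
\end{example}

The second shows that recurrences may be arbitrarily far apart.

\begin{example}\label{borromean}
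Let $J(a,b)$ be the knot obtained from one component of the Borromean rings by $1/a$ and $1/b$ surgery on the other two, $c_1$ and $c_2$. It is trivial if $ab=0$, and otherwise has nontrivial Alexander polynomial. By symmetry, $J(a,b)=J(b,a)$.

Fix $n$ and let $K=J(0,n)$. The curves $c_1,c_2$ still form an unlink, so they bound an annulus $A$ lying in a sphere, and $K_q=J(q,n-q)$. The link $K\cup\partial A$ is hyperbolic, the knot $K_q$ is trivial exactly when $q\in\{0,n\}$, and $K_q=K_{n-q}$ for every $q$.
\end{example}

The third shows that the constant in Theorem \ref{main} must grow with $k$.

\begin{example}
Let $K\cup c_1\cup\dots\cup c_k$ be a hyperbolic Brunnian link \cite{Ka}, and perform $1/(q-j)$ surgery on each $c_j$. The exteriors of the resulting knots form a twist family of rank $k$. They are solid tori for $q=1,\dots,k$ and are hyperbolic for large $q$. Hence $N(k)\ge k$.
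\end{example}

\section{Annulus twists and closures}\label{applications}

\begin{proof}[Proof of Theorem \ref{annulus} from Theorem \ref{main}]
The exteriors of the knots $K_q$ form a twist family of rank two. Knots with orientation-preservingly homeomorphic exteriors are isotopic \cite{GL}, so we may take $N=N(2)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{closures} from Theorem \ref{main}]
The exterior of $\psi\cup g^q(\phi)$ is obtained from that of $\psi\cup\phi$ by cutting along $S$ and regluing by $g^q$. Regluing by the $m$th power of the Dehn twist about a curve is the same as surgery on that curve along $\mu\pm m\lambda$, where $\lambda$ is the longitude determined by $S$. So the exteriors form a twist family of rank $k$, and we conclude as before.
\end{proof}

\section{A chart of universal radius}\label{chart}

Return to the setting of Section \ref{background}. Define holomorphic functions $w_j,w'_j$ on $U$ by
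\[
h_j(x)=w_j\,z_j(x)+w'_j\,\overline{z_j(x)}\qquad\text{for all }x\in H_1(T_j;\R).
\]
Let $w=(w_1,\dots,w_r)$, let $\rho=\pi/8$, and let $B\subset\C^r$ be the open Euclidean ball of radius $\rho$ about the origin.

\begin{proposition}\label{ball}
The map $w$ takes a neighborhood of the complete structure in $U$ biholomorphically onto $B$. On $B$ we have $w'_j=\sigma_jw_j$, where $\sigma_j$ is holomorphic and
\[
|\sigma_j(w)|\le |w|/\rho,\qquad A_j=|w_j|^2\big(1-|\sigma_j|^2\big).
\]
\end{proposition}
\begin{proof}
By the local description in Section \ref{background}, $w$ is a coordinate system near the complete structure, and $w'_j/w_j$ tends to $0$ there.

The determinant of $h_j\circ z_j^{-1}$ is $|w_j|^2-|w'_j|^2$, and its absolute value is $A_j$. This determinant does not vanish on the set $\{\gamma_j\ne\infty\}$. That set is connected, being the complement in a ball of a subspace of real codimension two. Hence $|w'_j|<|w_j|$ on it. Where $\gamma_j=\infty$, both $w_j$ and $w_j'$ vanish. By Riemann's extension theorem, $\sigma_j=w'_j/w_j$ extends to a holomorphic function on $U$ with $|\sigma_j|\le1$, and it vanishes at the complete structure.

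The equation $h_j(\gamma_j)=2\pi i$ gives $2\pi\le2|w_j|L(\gamma_j)$. Therefore
\[
|w|^2\ge\pi^2\sum_jL(\gamma_j)^{-2}.
\]
In particular, $|w|\ge\rho$ on $\partial U$, and $w$ vanishes only at the complete structure. Let $U_0$ be the component of $w^{-1}(B)$ containing that structure. Since $\overline U$ is compact, $w\colon U_0\to B$ is proper.

The fibers of this map are compact analytic sets, so each $w'_j$ is constant on every component of a fiber. But $(w,w')$ determines $\gamma$, so the fibers are finite. Thus $w\colon U_0\to B$ is a finite branched covering. The preimage of $0$ is a single point, at which $w$ is a local biholomorphism. So the covering has degree one and is biholomorphic. The Schwarz lemma now gives the bound on $\sigma_j$.
\end{proof}

Let $s_1,\dots,s_r$ be as in Theorem \ref{volume}, and let $Z_j(q)=z_j(s_j(q))$, a nonconstant complex polynomial. Put
\[
g_j=\frac1{Z_jZ_j^*},\qquad d_j(q)=\text{the distance from $q$ to the nearest root of $Z_j$}.
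\]
For real $q$ we have $g_j(q)=L(s_j(q))^{-2}$. If $q_0$ is real and $|q-q_0|\le d_j(q_0)/4D$, then factoring $Z_j$ shows that
\begin{equation}\label{comparable}
\tfrac34\le\frac{|Z_j(q)|}{|Z_j(q_0)|}\le\tfrac43\qquad\text{and}\qquad\tfrac34\le\frac{|Z^*_j(q)|}{|Z_j(q_0)|}\le\tfrac43 .
\end{equation}

Fix $0<\eta\le1/4$, to be chosen later, and put $L_0=100\sqrt k/\eta$. Call a real number $q$ \emph{long} if $|Z_j(q)|>L_0$ for every $j$. Proposition \ref{ball} allows us to continue the filled structures to complex values of $q$.

\begin{lemma}\label{extension}
Let $q_0$ be long, let $t_1,\dots,t_r\in[0,1]$ be not all zero, and let $d$ be the least of the numbers $d_j(q_0)$ with $t_j>0$. On the disc $|q-q_0|<d/4D$ there is a holomorphic function $w(q)$ with $|w(q)|<\eta\rho$ satisfying
\begin{equation}\label{fixed}
w_j=\frac{2\pi i\,t_j}{Z_j(q)+\sigma_j(w)Z_j^*(q)}
\end{equation}
when $t_j>0$, and $w_j=0$ when $t_j=0$. It depends continuously on the positive $t_j$. For real $q$, it is the structure with Dehn surgery coefficients $s_j(q)/t_j$.
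\end{lemma}
\begin{proof}
On the ball $|w|<\eta\rho$ we have $|\sigma_j|\le\eta\le1/4$. By \eqref{comparable}, the right side of \eqref{fixed} has modulus at most $17/L_0$. So these right sides define a holomorphic map of that ball into the concentric ball of radius $17\sqrt k/L_0<\eta\rho/2$. By the Earle--Hamilton theorem \cite{EH}, the map has a unique fixed point, which is the limit of the iterates of $0$. The fixed point therefore depends holomorphically on $q$ and continuously on $t$. For real $q$, equation \eqref{fixed} says that $h_j(s_j(q))=2\pi it_j$.
\end{proof}

\section{Volume along polynomial curves}\label{counting}

Keep the notation above, but allow $H$ to be disconnected. For long $q$, let $f(q)$ be the volume of $H$ minus the volume of the structure with coefficients $s_j(q)$. Neumann and Zagier \cite{NZ} showed that $f$ is asymptotic to $\pi^2\sum g_j$. We need a uniform version that controls all derivatives. It is important that each cusp contributes an error at its own scale $d_j$.

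\begin{lemma}\label{derivatives}
The function $f$ is real analytic on the set of long $q$. For each $m\ge1$ there is a constant $C_m$, depending only on $m$ and $D$, such that for all long $q$,
\[
\Big|f^{(m)}(q)-\pi^2\sum_jg_j^{(m)}(q)\Big|\le C_m\,\eta\sum_jg_j(q)\,d_j(q)^{-m}.
\]
\end{lemma}
\begin{proof}
Both $f$ and the two sums are additive over components, so we may assume that $H$ is connected. Fix a long $q_0$ and number the cusps so that $d_1(q_0)\ge\dots\ge d_r(q_0)$. We fill the cusps one at a time in this order. At the $j$th stage, take $t_i=1$ for $i<j$, take $t_j=t$, and take $t_i=0$ for $i>j$. By \eqref{schlafli}, for real $q$ near $q_0$,
\[
f(q)=\sum_jf_j(q),\qquad\text{where } f_j(q)=\int_0^1\frac{A_j(q,t)}{2t}\,dt
\]
and $A_j(q,t)$ is the visual area of $T_j$ during the $j$th stage.

By our choice of order, Lemma \ref{extension} applies at the $j$th stage on the disc $|q-q_0|<d_j(q_0)/4D$. Regard $w_j$ and $\sigma_j$ as functions of $q$ on this disc. Then $w_jw_j^*(1-\sigma_j\sigma_j^*)$ is a holomorphic extension of $A_j(q,t)$. By \eqref{comparable} and \eqref{fixed}, it equals $4\pi^2t^2g_j(q)(1+O(\eta))$, with an absolute implied constant.

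Consequently $f_j$ extends holomorphically to the disc, where $|f_j-\pi^2g_j|=O(\eta)\,g_j(q_0)$. Cauchy's estimates give the result.
\end{proof}

The derivatives of the $g_j$ may cancel one another. The next lemma, in the spirit of Tur\'an's power sum inequalities \cite{Tu}, says that they cannot do so to all of the first few orders at once.

\begin{lemma}\label{turan}
There are constants $m_*$ and $c>0$, depending only on $k$ and $D$, with the following property. If $Z_1,\dots,Z_r$, with $1\le r\le k$, are nonconstant complex polynomials of degree at most $D$, and $q\in\R$ is a root of none of them, then for some $m$ with $1\le m\le m_*$,
\begin{equation}\label{lower}
\Big|\sum_jg_j^{(m)}(q)\Big|\ge c\sum_jg_j(q)\,d_j(q)^{-m}.
\end{equation}
\end{lemma}
\begin{proof}
Suppose not. Then there is a sequence of examples in which the $\nu$th violates \eqref{lower} with $c=1/\nu$ for every $1\le m\le\nu$. We may assume that $r$ is constant and $q=0$. Write $d_j=d_j(0)$ and $b_{j,m}=g_j(0)d_j^{-m}$. Pass to a subsequence along which all ratios $d_i/d_j$ and $b_{i,m}/b_{j,m}$ converge in $[0,\infty]$. Let $I_m$ be the set of $j$ for which $b_{j,m}/\max_ib_{i,m}$ does not tend to $0$.

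Suppose $d_i/d_j\to0$. If the limit of $b_{i,m}/b_{j,m}$ is positive for one $m$, then it is infinite for all larger $m$. So this limit is either $0$ for all $m$ or $\infty$ for all large $m$. If instead $d_i/d_j$ has a finite positive limit, then whether the limit of $b_{i,m}/b_{j,m}$ is zero, finite and positive, or infinite does not depend on $m$.

It follows that there is an $m_0\geq1$ such that $I_m$ is a fixed nonempty set $I$ for all $m\ge m_0$. Moreover, for $i,j\in I$ the ratios $d_i/d_j$ and $g_i(0)/g_j(0)$ have finite positive limits.

Rescale the variable, and multiply all the $Z_j$ by a common constant, so that $d_j=g_j(0)=1$ for one $j\in I$. This does not affect \eqref{lower}. For $j\in I$, the reciprocals of the roots of $Z_j$ remain in a compact set, and the largest stays away from $0$. After passing to a subsequence, $Z_j/Z_j(0)$ therefore converges to a nonconstant polynomial. So $\sum_{j\in I}g_j$ converges near $0$ to a rational function $g$ with $g(0)>0$ and $g(\infty)=0$. Such a function is not a polynomial, so $g^{(m)}(0)\ne0$ for some $m\ge m_0$.

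Fix this $m$. For $j\notin I$, Cauchy's estimates bound $|g_j^{(m)}(0)|$ by a constant times $b_{j,m}$, which tends to $0$. Hence the left side of \eqref{lower} tends to $|g^{(m)}(0)|>0$, while $\sum_jb_{j,m}$ has a finite limit. This contradicts the choice of the sequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{volume}]
Choose $\eta$ so that $C_m\eta<\pi^2c$ for all $m\le m_*$. Then $L_0$ depends only on $k$ and $D$, so almost all integers are long by Lemma \ref{short}. If $q$ is a long integer, then $H(s(q))$ is hyperbolic by Theorem \ref{HK}, and its volume is $\vol(H)-f(q)$.

Let $E_m$ be the set of long real $q$ satisfying \eqref{lower}. By Lemma \ref{turan}, the sets $E_1,\dots,E_{m_*}$ cover all long $q$. As the roots and leading coefficients of the $Z_j$ vary, the sets $E_m$ form a semialgebraic family of subsets of $\R$ that depends only on $k$, $D$ and $m$. Each $E_m$ is therefore a union of a bounded number of intervals and points \cite{BCR}.

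By Lemma \ref{derivatives}, $f^{(m)}$ does not vanish on $E_m$. By Rolle's theorem, $f$ takes each value at most $m$ times on each of these intervals. Hence $f$ takes each value a bounded number of times.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{mainproof}

Here is the statement again.

\begin{mainthm}
For each $k$ there is a constant $N(k)$ such that, in every twist family of rank $k$, either every $M_q$ is orientation-preservingly homeomorphic to $M_0$, or no manifold is homeomorphic to $M_q$ for more than $N(k)$ values of $q$.
\end{mainthm}

We use two topological invariants. The first, $\vol(M)$, is the total volume of the hyperbolic JSJ pieces of the prime summands of $M$. The second, $\Theta(M)$, is the sum of the following nonnegative numbers $\Theta(Y)$ over the prime summands $Y$.

If $\pi_1(Y)$ is finite, let $\Theta(Y)=|\pi_1(Y)|^2$. If $Y$ is a Sol manifold, then $\pi_1(Y)$ has a unique maximal normal subgroup isomorphic to $\Z^2$, with quotient infinite cyclic or infinite dihedral. A generator of the maximal infinite cyclic subgroup of the quotient acts on $\Z^2$, and we let $\Theta(Y)$ be the square of its trace. If $Y$ is $S^2\times S^1$, a closed Euclidean manifold, a solid torus, $T^2\times I$ or a Klein piece, let $\Theta(Y)=0$.

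In all other cases, each JSJ piece of $Y$ is hyperbolic, is a Klein piece, or has a Seifert fibration that is unique up to isomorphism. We call pieces of the last kind \emph{ordinary}. Give each boundary torus of each piece a \emph{frame}, as follows. For a hyperbolic piece, take an orthonormal basis of $H_1(T;\R)$ for normalized length. For a Klein piece, take the two fiber classes. For an ordinary piece, take the fiber class alone. Let $\Theta(Y)$ be the sum of:
\begin{enumerate}
\item[(T1)] $a^2$, for each singular fiber of multiplicity $a$ in an ordinary piece;
\item[(T2)] $\sum\Delta(v,v')^2$, for each JSJ torus, where $v$ and $v'$ run over the frames from its two sides;
\item[(T3)] $e(P)^2$, for each ordinary piece $P$ disjoint from $\partial Y$.
\end{enumerate}
Here $e(P)$ is a relative Euler number, much as in \cite{LW}. On a boundary torus of $P$ with fiber $\xi$, form the class $u=\sum\Delta(\xi,v')v'$, where $v'$ runs over the frame from the other side. Then $\Delta(\xi,u)>0$. Choose a section of $P$ away from the singular fibers. Write each class $u$, and the meridian of each singular fiber, as $a$ times the section plus $b$ times the fiber, and put $e(P)=-\sum b/a$. Up to sign, this is independent of the section. None of these quantities depends on the choice of orthonormal bases.

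\begin{proposition}\label{structure}
Let $X$ be a minimal presentation with at most $k$ sites, and let $Y$ be a prime summand of $X$ that carries a site. For almost all $q$, the following hold.
\begin{enumerate}
\item The manifold $Y(q)$ is prime. Its hyperbolic JSJ pieces are obtained from those of $Y$ by filling a fixed, possibly empty, set of cusps along nonconstant polynomial slopes of degree at most $k$. The number of filled cusps is at most the number of sites on $Y$.
\item If no cusp is filled in (1), then $\Theta(Y(q))$ agrees with a rational function of bounded degree that tends to infinity with $q$.
\end{enumerate}
\end{proposition}

\begin{proof}
We repeatedly discard the integers at which a nonconstant polynomial of bounded degree takes one of a bounded number of values. This happens a bounded number of times.

\smallskip
\textbf{Case 1:} $Y$ is a solid torus or $T^2\times I$.

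By Lemma \ref{minimal}(1), either $Y$ is a solid torus whose meridian $\mu$ is not the direction of its site, or $Y$ is $T^2\times I$ with two sites of different directions. The order of $\pi_1(Y(q))$ is then the absolute value of $\Delta(\mu,s(q))$ or of $\Delta(s'(q),s(q))$, unless this vanishes. Both are nonconstant polynomials, so the proposition holds.

\smallskip
From now on $Y$ is a union of pieces. Recall that if two Seifert pieces meet along a JSJ torus, their fibers there are different slopes, whichever fibrations are used.

Call a piece $P$ \emph{thin} if it carries a passive site $(\alpha,\lambda,n)$ and $P(\alpha)\cong T^2\times I$. Filling this site along $s(q)$ turns $P$ into a product that inserts the twist $\tau_\lambda^{\pm nq}$ between its other two boundary tori. By Lemma \ref{minimal}(2), each of those tori is a JSJ torus or an active site. A chain of $m$ consecutive thin pieces thus inserts a product $G(q)$ as in Lemma \ref{pingpong}, with $m\le k$. We allow $m=0$, in which case $G(q)$ is the identity.

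\smallskip
\textbf{Case 2:} Every piece of $Y$ is thin.

The pieces form either a chain with an active site at each end, or a cycle. For a chain, the order of $\pi_1(Y(q))$ is the absolute value of $\Delta(s'(q),G(q)s(q))$. By Lemma \ref{pingpong}, this polynomial has degree $m+2$.

For a cycle, $Y(q)$ is a torus bundle with monodromy $G_0G(q)$, for a constant matrix $G_0$. Up to sign, the coefficient of $q^m$ in the trace is
\[
n_1\cdots n_m\;\Delta(\lambda_1,G_0\lambda_m)\prod_{i<m}\Delta(\lambda_{i+1},\lambda_i).
\]
This is nonzero, because adjacent fibers differ. So $Y(q)$ is a Sol manifold for almost all $q$, and the proposition holds.

\smallskip
\textbf{Case 3:} Some piece of $Y$ is not thin.

Each active site is joined to a piece $P$ that is not thin by a chain of $m\ge0$ thin pieces. Filling the site and the chain fills a boundary torus of $P$ along the slope $G(q)s(q)$, which we call an \emph{active slope} of $P$. It is a nonconstant polynomial of degree at most $k$. If $P$ is Seifert fibered, its leading coefficient is not a multiple of the fiber. For $m=0$ this is the definition of an active site, and for $m\ge1$ it follows from Lemma \ref{pingpong}.

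Let $P(q)$ be the result of filling $P$ along its active slopes and at its passive site, if it has one. Then $Y(q)$ is obtained by gluing the manifolds $P(q)$ together, with a product $G(q)$ inserted in each gluing.

If $P$ is hyperbolic, then so is $P(q)$ for almost all $q$, by Theorem \ref{volume}. If $P$ is Seifert fibered, each active slope creates a singular fiber of multiplicity $|a(q)|$, where $a$ is a nonconstant polynomial. We discard those $q$ for which some $|a(q)|\le6$. We then claim:
\begin{enumerate}
\item[$(*)$] If the Seifert piece $P$ has an active slope, or if $P(q)$ has boundary, then the base orbifold of $P(q)$ is not a sphere with at most two holes and cone points in total.
\end{enumerate}
Indeed, if the base of $P$ is planar, it has at least three holes and cone points in total. Filling an active slope preserves this total, and filling the passive site lowers it by at most one. So if $(*)$ fails, the total is three, $P$ has a passive site whose filling creates no singular fiber, and $P$ has a second boundary torus. Then $P(\alpha)$ is $T^2\times I$ or a solid torus. The first is impossible because $P$ is not thin, and the second by Lemma \ref{minimal}(2).

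\smallskip
\textbf{Case 3a:} Some $P(q)$ is a closed Seifert manifold, so that $Y(q)=P(q)$.

The Euler number $e(q)$ is a rational function of bounded degree. Suppose first that $P$ has no active slope. Then it has a passive site, the base orbifold is independent of $q$, and $e(q)=e(0)\pm nq$. Discard the value, if any, with $e(q)=0$. If the base has positive Euler characteristic, then $|\pi_1(Y(q))|$ is a constant multiple of $|e(q)|$. Otherwise $Y(q)$ is ordinary, and $\Theta(Y(q))$ is a constant plus $e(q)^2$. In both cases the proposition holds.

Now suppose that $P$ has an active slope. The base has a cone point of order $|a(q)|\ge7$. By $(*)$, it is hyperbolic, or is $S^2(2,2,|a|)$, or is $\R P^2(|a|)$, and which of these occurs is independent of $q$. In the first case, $\Theta(Y(q))$ is the sum of the terms (T1) and $e(q)^2$, and is at least $a(q)^2$. In the other two cases $ae$ is a nonzero integer and $|\pi_1(Y(q))|=4|e|a^2\ge4|a|$. Again the proposition holds.

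\smallskip
\textbf{Case 3b:} No $P(q)$ is a closed Seifert manifold.

By $(*)$, each Seifert manifold $P(q)$ has incompressible boundary and is not $T^2\times I$. If it is a Klein piece, then $P$ has no active slope.

Consider the frames of such a $P(q)$. They consist of constant fiber classes of $P$, with one exception. If $P(q)$ is a Klein piece and $P$ carries a passive site with direction $\lambda$, then the second fiber class of $P(q)$ has the form $\tau_\lambda^{\pm nq}(\lambda')$. So in every case, a frame vector is a polynomial whose leading coefficient is a multiple of a fiber of $P$.

Suppose two Seifert manifolds $P(q)$ and $P'(q)$ are glued through a chain of length $m\ge0$. Let $v$ and $v'$ be frame vectors on the two sides. Since adjacent fibers in $Y$ differ, Lemma \ref{pingpong} shows that
\begin{equation}\label{pairing}
\Delta\big(v'(q),G(q)v(q)\big)\ \text{ is a nonzero polynomial of degree }\deg v+\deg v'+m .
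\end{equation}
We discard its roots. Only a bounded number of these polynomials are nonconstant.

It may be that $Y(q)$ is the union of two Klein pieces. Then the gluing matrix $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, in the bases given by the fibers, has four nonzero entries. So $Y(q)$ is a Sol manifold and $\Theta(Y(q))=4(ad+bc)^2$. Since $Y$ has a site, \eqref{pairing} shows that some entry is nonconstant. As $ad-bc=\pm1$, it follows that $\Theta(Y(q))$ tends to infinity, and the proposition holds.

Otherwise, since fibers do not match, the manifolds $P(q)$ are the JSJ pieces of the irreducible manifold $Y(q)$. This proves (1).

For (2), assume that no hyperbolic piece has an active slope, so that the frames of hyperbolic pieces are constant. Each of the terms (T1)--(T3) is then a nonnegative rational function of $q$ of bounded degree. Only a bounded number of them are nonconstant, because a term can vary only at or next to a site or a chain of positive length. It remains to find one term that tends to infinity.

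If there is an active slope, the corresponding term (T1) does. Suppose there is none, but some gluing has $m\ge1$, or some $P(q)$ is a Klein piece with a passive site. Then a term (T2) tends to infinity, by \eqref{pairing}. If one side of the torus is hyperbolic, the same degree count applies, since its frame contains a vector that is not a multiple of the adjacent twisting direction.

In the remaining case, there are no thin pieces, and every site is a passive site on some $P$ for which $P(q)$ is ordinary. All frames are constant. Such a piece $P$ has no free torus by Lemma \ref{minimal}(2), so it contributes a term (T3). Since $e(P(q))=e(P(0))\pm nq$, this term tends to infinity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $X$ be a minimal presentation of $(M_q)$. It has at most $k$ sites. If it has none, then every $M_q$ is orientation-preservingly homeomorphic to $X$.

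Otherwise, $M_q$ is the connected sum of a fixed manifold and the manifolds $Y(q)$, where $Y$ runs over the prime summands of $X$ that carry sites. Apply Proposition \ref{structure} to each of these.

Suppose that some cusp of a hyperbolic piece is filled. Let $H$ be the disjoint union of the hyperbolic pieces with filled cusps. For almost all $q$, the invariant $\vol(M_q)$ is a constant plus $\vol(H(s(q)))$, where $s$ consists of at most $k$ nonconstant polynomial slopes of degree at most $k$. By Theorem \ref{volume}, it takes each value a bounded number of times.

If no cusp is filled, then for almost all $q$ the invariant $\Theta(M_q)$ agrees with a nonconstant rational function of bounded degree. So it takes each value a bounded number of times. In either case, each homeomorphism type occurs a bounded number of times.
\end{proof}

\section{Hyperbolic annulus twists}\label{hypannulus}

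\begin{twicethm}
There is a universal constant $N'$ such that, whenever the link $K\cup\partial A$ is hyperbolic, one can discard at most $N'$ values of $q$ so that no three of the remaining knots $K_q$ are isotopic.
\end{twicethm}

For this we use the complex volume $\vol+i\operatorname{CS}$, an invariant of oriented hyperbolic manifolds defined modulo $i\pi^2\Z$. Its change under Dehn filling is given by a formula of Neumann--Zagier \cite{NZ} and Yoshida \cite{Yo}. See \cite{Ne} for manifolds with remaining cusps, and \cite{KK} for continuation along paths of representations.

The formula says that, for a filling in our chart, the complex volume decreases by
\begin{equation}\label{cvol}
\Psi=\frac\pi2\sum_j\ell_j+F(w).
\end{equation}
Here the $\ell_j$ are the complex lengths of the core geodesics. The function $F$ is holomorphic and vanishes at the complete structure, and $dF$ is a universal constant times $\sum_j\big(h_j(x_j)\,dh_j(y_j)-h_j(y_j)\,dh_j(x_j)\big)$, for oriented integral bases $x_j,y_j$. In our coordinates this sum is $\pm2i\sum_jw_j^2\,d\sigma_j$. So Proposition \ref{ball} and Cauchy's estimates give $|F(w)|=O(|w|^3)$ for $|w|\le\rho/4$. All implied constants in this section are universal.

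\begin{proof}[Proof of Theorem \ref{twice}]
Let $H$ be the complement of $K\cup\partial A$, and take $s_1(q)=\mu_1+q\lambda_1$ and $s_2(q)=\mu_2-q\lambda_2$. Write $Z_j(q)=b_j(q-p_j)$, where $b_j=\pm z_j(\lambda_j)$. Since $|\Delta(\mu_j,\lambda_j)|=1$, we have $|b_j|^2\,|\im p_j|=1$. Since the two twists have opposite signs, $p_1$ and $p_2$ lie in opposite half-planes; say $\im p_1>0$. Put
\[
Q(q)=(q-p_1)(q-p_2),\qquad\Psi_0(q)=-i\pi^2\Big(\frac1{q-p_1}-\frac1{q-p_2}\Big)=\frac{-i\pi^2(p_1-p_2)}{Q(q)}.
\]
For real $q$ we have $\re\Psi_0(q)=\pi^2\big(g_1(q)+g_2(q)\big)$.

Let $d(q)=\min_j|q-p_j|$, and fix a sufficiently small universal $\eta$. Discard the integers that are not long, and those with $d(q)\le100$. The number discarded is universally bounded.

Let $q_0$ be a remaining integer, and apply Lemma \ref{extension} with $t_1=t_2=1$ on the disc $|q-q_0|<d(q_0)/4$. The curve $\lambda_j$ is isotopic to the core of the $j$th filling, so we may take $\ell_j=\pm h_j(\lambda_j)$. The sign that makes the real part positive is independent of $q$. Thus $\Psi$ extends holomorphically to the disc. By \eqref{fixed},
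\[
\pm h_j(\lambda_j)=2\pi i\,\frac{b_j+\sigma_j\bar b_j}{Z_j+\sigma_jZ_j^*}=\frac{2\pi i}{q-p_j}+2\pi i\,\frac{\sigma_j(\bar b_jZ_j-b_jZ_j^*)}{Z_j(Z_j+\sigma_jZ_j^*)} .
\]
The expression $\bar b_jZ_j-b_jZ_j^*$ is a constant of modulus $2$, so the last term is $O(\eta)g_j(q_0)$. Likewise $|F(w)|=O(\eta)\big(g_1(q_0)+g_2(q_0)\big)$. Since $\pi^2(g_1+g_2)(q_0)\le|\Psi_0(q_0)|$, formula \eqref{cvol} gives $\Psi=\Psi_0\,(1+O(\eta))$ on the disc. Equivalently,
\begin{equation}\label{R}
R:=\frac{-i\pi^2(p_1-p_2)}{\Psi}=Q\,(1+O(\eta))\qquad\text{for }|q-q_0|<d(q_0)/4 .
\end{equation}

Suppose that three distinct remaining integers $q_1,q_2,q_3$ give isotopic knots. The numbers $\Psi(q_i)$ agree modulo $i\pi^2\Z$. They have modulus less than $\pi^2/40$, because $d(q_i)>100$, so they are equal. Let $c$ be the common value of $R(q_i)$, and let $\zeta_1,\zeta_2$ be the roots of $Q-c$.

Write $\delta_j=q_i-p_j$, so that $Q(q_i+x)=Q(q_i)(1+x/\delta_1)(1+x/\delta_2)$. Apply Cauchy's estimate to the quadratic coefficient if $|\delta_1|$ and $|\delta_2|$ are within a factor of two of each other, and to the linear coefficient otherwise. This shows that the supremum of $|Q-c|$ on the disc of radius $d(q_i)/4$ about $q_i$ is at least $|Q(q_i)|/32\ge|c|/40$. Comparing the factors of $Q-c$ at two points of this disc, we find that for every $x$ in it,
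\begin{equation}\label{cartan}
|Q(x)-c|\ge\frac{|c|}{100}\prod_{m=1}^2\min\Big(1,\frac{|x-\zeta_m|}{d(q_i)}\Big).
\end{equation}

By \eqref{R}, $|Q(q_i)-c|=O(\eta)|c|$. So \eqref{cartan} shows that each $q_i$ is within $O(\sqrt\eta)\,d(q_i)$ of $\zeta_1$ or $\zeta_2$. We may assume that $q_1$ and $q_2$ are both this close to $\zeta_1$. Put $\delta=d(\zeta_1)$.

If $|\zeta_1-\zeta_2|>\delta/20$, consider the circle of radius $\delta/40$ about $\zeta_1$. It encloses $q_1$, $q_2$ and exactly one root of $Q-c$. Otherwise, consider the circle of radius $\delta/10$ about $\zeta_1$. It encloses $q_1$, $q_2$, $q_3$ and both roots of $Q-c$.

In either case the circle lies in the disc about $q_1$. For small $\eta$, \eqref{R} and \eqref{cartan} give $|R-Q|<|Q-c|$ on the circle. By Rouch\'e's theorem, $R-c$ has exactly one zero inside it in the first case, and exactly two in the second. Both conclusions are contradictions.
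\end{proof}

\end{document}
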